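\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thm*}{Theorem}
\newtheorem*{cor*}{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\A}{\mathbb A}
\newcommand{\C}{\mathbf C}
\newcommand{\R}{\mathbf R}
\newcommand{\PP}{\mathbb P}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\fX}{\mathfrak X}
\newcommand{\fY}{\mathfrak Y}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\lt}{\mathrm{lt}}
\newcommand{\ord}{\mathrm{ord}}
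\newcommand{\MS}{\mathrm{SS}}
\newcommand{\RHom}{\mathrm{RHom}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\title[Nonlinear Fourier transforms]{Nonlinear Fourier Transforms via Symplectomorphisms of Cotangent Bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ and $Y$ be smooth affine real varieties with volume forms. We show that every exact algebraic symplectomorphism $T^*X\to T^*Y$ is realized by a unitary operator $L^2(X(\R))\to L^2(Y(\R),\cL)$, where $\cL$ is a flat line bundle. This operator identifies the Schwartz spaces, carries differential operators exactly to differential operators, and is unique up to phases. As a consequence, over $\R$ and $\C$ the Weil representation extends to the group of all polynomial symplectomorphisms, and every $*$-automorphism of a Weyl algebra is unitarily implemented in the Schr\"odinger representation. The proof uses flops in semistable degenerations, reduction modulo $p$, and the microlocal theory of sheaves.
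\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The Fourier transform on a real vector space $V$ can be seen in three ways. It is a symplectomorphism $T^*V\to T^*V^*$, an isomorphism between the rings of differential operators on $V$ and $V^*$, and a unitary operator between their $L^2$-spaces. The Gelfand--Graev action \cite{GK} and the intertwiners of Braverman and Kazhdan \cite{BK} are nonlinear examples of the same pattern. In the relative Langlands program, a change of polarization is expected in general to produce such a Fourier transform \cite[Section~10]{BZSV}; see also \cite{Mod}.

Grantcharov and Slipper \cite{GS} constructed the quasi-classical Braverman--Kazhdan intertwiners for $\mathrm{SL}_n$. They summarize the general expectation in a triangle. A Poisson isomorphism between $\C[T^*X]$ and $\C[T^*Y]$ should give, by deformation quantization, an isomorphism between $D(X)$ and $D(Y)$. By geometric quantization it should give an intertwiner $L^2(X(F))\to L^2(Y(F))$ for each local field $F$. The transforms mentioned above are all built from a group action or an explicit kernel.

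We prove that the geometric quantization exists for smooth affine varieties with volume forms over the archimedean fields, with no further structure. Write $D_\hbar(X)$ for the Rees algebra of the ring of differential operators on half-forms, and $\cS$ for the Schwartz space. A symplectomorphism is \emph{exact} if it preserves the Liouville form up to the differential of a regular function. Our main result is the following.

\begin{thm*}[Theorem~\ref{main}]
Let $X$ and $Y$ be smooth affine real varieties with algebraic volume forms, let $\varphi:T^*X\to T^*Y$ be an exact symplectomorphism defined over $\R$, and let $\sigma\in\R^\times$. There are a unitary local system $\cL$ of rank one on $Y(\R)$ and a unitary operator
\[
\cF_\varphi:L^2(X(\R))\longrightarrow L^2(Y(\R),\cL)
\]
which maps $\cS(X(\R))$ onto $\cS(Y(\R),\cL)$ and satisfies
\[
b\,\cF_\varphi=\cF_\varphi\,\alpha_\varphi(b)\qquad\text{for all }b\in D_\hbar(Y),\quad \hbar=1/(i\sigma).
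\]
Here $\alpha_\varphi:D_\hbar(Y)\to D_\hbar(X)$ is a canonical isomorphism lifting $\varphi^*$. The pair $(\cL,\cF_\varphi)$ is unique up to a phase on each connected component.
\end{thm*}

The field $\C$ is covered by restriction of scalars. Exactness is only a normalization (Section~\ref{nonexact}), while $\cL$ cannot be omitted (Section~\ref{circle}). The theorem has two consequences for affine space.

\begin{cor*}[Corollaries~\ref{weil} and~\ref{spatial}]
For $F=\R$ or $\C$, the Weil representation on $L^2(F^n)$ extends to a projective unitary representation of the group of all polynomial symplectomorphisms of $F^{2n}$, preserving the Schwartz space. Every $*$-automorphism of the $n$th Weyl algebra is conjugation by a unitary operator of $L^2(\R^n)$ preserving the Schwartz space.
\end{cor*}

For products of linear maps and shears these statements are classical, and for $\R^2$ there are no other cases \cite{Dix}. Our proof uses no factorization of $\varphi$.

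There are two difficulties. The first is to construct $\alpha_\varphi$. For affine space this is the conjecture of Belov-Kanel and Kontsevich \cite{BKK}. A proof of that conjecture was announced in \cite{BEY}, Dodd \cite{Dodd} treats its Morita version, and Tikaradze \cite{Tik} showed that $D(X)$ determines $T^*X$. We use none of these three works, since we need general varieties and a lift that includes the generating function of $\varphi$. We obtain it by transporting a formal quantization through a sequence of flops.

The second difficulty is analytic. The operators $\alpha_\varphi(b)$ have high order and are not elliptic, so it is not clear that the symmetric ones are even essentially self-adjoint. We show that the equations for the kernel of $\cF_\varphi$ form a regular holonomic system after one variable is added. Its tempered solutions are then a topological invariant, which we compute. Any nonzero solution turns out to be a multiple of a unitary operator.

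Several ideas are borrowed. The extra variable and the use of transposition come from \cite{PS}, and the half-plane in Section~\ref{real} is modeled on Tamarkin's category \cite{Tam}. The flops are Kulikov's modifications of type~I \cite{Kul} with parameters. The reduction modulo $p$ follows \cite{Tsu,BKK}.

Our results do not cover non-archimedean fields. Nor do they cover quasi-affine varieties with singular affine closure, such as the spaces $G/[P,P]$ of \cite{GS}.

\section{Quantizations and Flops}

In this section we work with complex manifolds.

\subsection{Log symplectic families}
A \emph{star-algebra} is a sheaf $\cA$ of $\C[[h]]$-algebras with $\cA/h\cA=\cO$ which is locally $\cO[[h]]$ with a product given by bidifferential operators.

\begin{defn}
A \emph{family} is a manifold $\fY$ of dimension $2m+1$ with a function $t$ and a closed nondegenerate relative logarithmic $2$-form $\omega$. We require $\fY_0=\{t=0\}$ to be a reduced simple normal crossing divisor without triple points, and denote its double locus by $D$. A \emph{quantization} of $\fY$ is a star-algebra with a central lift of $t$, also written $t$, such that near each point of $D$ we have $t=\hat y\hat y'$ for lifts $\hat y,\hat y'$ of equations of the two branches.
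\end{defn}

The form $\omega^m\wedge dt$ is holomorphic and nowhere zero. Hence $K_V=-D$ on each component $V$ of $\fY_0$. A holomorphic map between families that preserves $t$ and $\omega$ is a local isomorphism.

\begin{lemma}\label{coords}
Let $\Sigma\subset N$ be an analytic subset of codimension at least $2$ in a manifold, and let $\cA$ be a star-algebra on $N\setminus\Sigma$. If a coordinate system $(x_i)$ of $N$ lifts to sections $\hat x_i$ of $\cA$, then the direct image of $\cA$ is a star-algebra on $N$.
\end{lemma}

\begin{proof}
In a local trivialization, solving the differential equation in each $\lambda_i$ order by order gives
$e^{\lambda_1\hat x_1}\cdots e^{\lambda_r\hat x_r}=e^{\lambda\cdot x}\sum h^kP_k(x,\lambda)$, with $P_0=1$ and $P_k$ polynomial in $\lambda$. So $\sum h^kP_k(x,\partial)$ is the unique series of differential operators $\cO\to\cA$ sending monomials in $x$ to ordered monomials in $\hat x$. These series glue and trivialize $\cA$ on $N\setminus\Sigma$. The coefficients of the product extend by Hartogs' theorem.
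\end{proof}

\subsection{The extension theorem}
Let $N$ be a polydisc with coordinates $t,z_1,\dots,z_{2m}$ and a relative symplectic form $\omega_N$. Let $\Delta$ be a connected smooth hypersurface in $\{t=0\}$. Let $g:N\dashrightarrow\fY$ be a meromorphic map to a family, holomorphic off $\Delta$ and preserving $t$ and the $2$-forms. The graph of $g$ is proper over $N$. We write $g[\delta]\subset\fY$ for its fibre over $\delta\in\Delta$.

\begin{prop}\label{key}
Assume that
\begin{enumerate}
\item[(a)] each $z_i$ is the pullback of a meromorphic function on $\fY$ with poles only on $\fY_0$;
\item[(b)] for general $\delta$, no curve in $g[\delta]$ lies in $D$.
\end{enumerate}
If $\cA$ is a quantization of $\fY$, then $g^*\cA$ extends to a star-algebra near some point of $\Delta$.
\end{prop}

\begin{proof}
``General'' means outside a countable union of proper analytic subsets. We freely move $\delta$ to a nearby general point and shrink $N$ and $\fY$. Thus we may fix a resolution $\pi:W\to N$ of $g$ whose exceptional divisors are $\PP^1$-bundles over $\Delta$. Put $f=g\circ\pi$.

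Let $P$ be the least effective divisor on $\fY$ bounding the poles of all the $z_i$. Let $H\sim P$ be a general member of the linear system spanned by $1,z_1,\dots,z_{2m}$. It contains no component of $\fY_0$. We use induction on the multiset of multiplicities of $H$ along the curves in $g[\delta]$, for general $\delta$. Replacing an entry by finitely many smaller ones is a well-founded relation.

\smallskip\noindent\textbf{(1) A negative curve.}
Suppose that $P$ misses $g[\delta]$. Then $(t,z)$ is a holomorphic left inverse of $g$ near $g[\delta]$. It preserves volume forms, so it is a local isomorphism. The connected set $g[\delta]$ is therefore a point, $g$ extends as a local isomorphism, and we are done.

Otherwise $f^*P$ is a nonzero effective divisor. It is $\pi$-exceptional, because the $z_i$ are holomorphic on $N$ and $g$ is a local isomorphism off $\Delta$. By negative definiteness on a transversal surface, some exceptional divisor $E$ satisfies $f^*P\cdot E_\delta<0$. Put $C=f(E_\delta)$, so that $H\cdot C<0$. By (b), $C$ lies in a unique component $V$ of $\fY_0$. Since $P$ is supported on $\fY_0$ and $\cO(V)$ is trivial away from $D$, the curve $C$ meets $D$.

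\smallskip\noindent\textbf{(2) Its normal bundle.}
The forms $f^*\omega$ and $\pi^*\omega_N$ have the same restriction to $E$. It has rank $2m-2$, and its kernel contains the fibres $E_\delta$. These fibres are not contracted, so $f|_E$ has rank at least $2m-1$. Hence $f(E)$ lies in a unique component $A$ of $H\cap V$, and $C$ is tangent to the kernel of $\omega|_A$. A general $C$ lies in no other component of $H\cap V$, so $A\cdot C<0$ on $V$.

Choose a small hypersurface $U\subset\Delta$ through $\delta$ on which $\omega_N$ restricts to a symplectic form $\omega_U$. Normalizing the curves $f(E_u)$ gives a map $\nu:U\times\PP^1\to A$ which is birational onto its image on each fibre and satisfies $\nu^*\omega=\omega_U$.

We claim that $\nu$ is generically immersive on each hypersurface $T$ dominating $U$. This is clear if $\nu(T)\not\subset D$. Otherwise write $\omega|_V=d\log y\wedge a+b$ locally, with $D=\{y=0\}$ and $a,b$ holomorphic. Near a general point of $T$ we have $\nu^*y=\lambda^e$ with $T=\{\lambda=0\}$. As $\nu^*\omega$ is holomorphic, $\nu^*a=a_1\,d\lambda+\lambda a_2$. Thus $d\log\lambda\wedge\nu^*a=d\lambda\wedge a_2$ restricts to zero on $T$. So $\nu^*b|_T=\omega_U|_T$ is nondegenerate, which proves the claim.

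It follows that $\nu$ has discrete fibres for general $\delta$. Its lift to the normalization $A'$ of $A$ is unramified along every such $T$. Indeed, a local deck transformation would preserve $\omega_U$, so it would permute the fibres. Since it fixes $T$, it would preserve each fibre, contradicting birationality on fibres. So a general fibre maps to the smooth locus of $A'$, and the lift is \'etale along it. If $\mathfrak c\geq0$ is the conductor on $A'$, adjunction gives
\[
-D\cdot C+A\cdot C=-2+\mathfrak c\cdot C .
\]
Therefore $D\cdot C=1$, $A\cdot C=-1$ and $\mathfrak c\cdot C=0$. Thus $A$ is smooth along $C$ and $\nu$ is \'etale. Two points of a fibre with the same image would again give a local identification preserving that fibre. So $\nu$ is an open embedding once $U$ is small. The normal bundle of $A$ in $\fY$ restricts to $\cO(-1)^2$ on $C$, and $C$ meets exactly one other component $V'$, transversally at one point.

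\smallskip\noindent\textbf{(3) The flop.}
A curve of $g[\delta]$ contained in $A$ is tangent to the kernel of $\omega|_A$, by the argument that began (2). So we can choose a ball $U'\subset U$ about $\delta$ such that $g[\delta]$ misses $\nu(\partial U'\times\PP^1)$. Delete this compact set from $\fY$ and shrink $N$. Now $A_0=\nu(U'\times\PP^1)$ is closed. Blow it up and contract the other ruling of the exceptional divisor \cite{FN}. We obtain a manifold $\fY^+$ with a flopped locus $A_0^+$, ruled by curves $C^+$.

The transform of $V'$ is smooth and contains $A_0^+$. The transform of $V$ is smooth and meets each $C^+$ transversally at one point. The form $\omega$ extends by Hartogs' theorem, and stays nondegenerate because it is so in codimension one. Hence $\fY^+$ is a family, and $g^+:N\dashrightarrow\fY^+$ satisfies our hypotheses near a general $\delta$. Intersecting on the blow-up gives
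\[
\operatorname{mult}_{A_0^+}H^+=\operatorname{mult}_{A_0}H+H\cdot C<\operatorname{mult}_{A_0}H .
\]
So the multiset has decreased.

\smallskip\noindent\textbf{(4) Flopping the quantization.}
By \cite[Theorem~2]{Fuj}, the curves $C$ and $C^+$ have neighborhoods $\fY_1$ and $\fY_1^+$ that are proper over a common Stein contraction. The line bundle $\cO(-V')$ has degree $-1$ on $C$, and its transform has degree $1$ on $C^+$. Both curves have conormal bundle $\cO(1)^2\oplus\cO^{2m-2}$. By the theorem on formal functions, $H^1(\fY_1,\cO(-V'))=0$, and the sections of the transform generate its $1$-jets along $C^+$. The two bundles have the same sections.

Let $\mathcal J\subset\cA|_{\fY_1}$ consist of the sections that are divisible by $t$ away from $V$. Near a double point $\mathcal J=\hat y'\cA$, where $\hat y'$ lifts an equation of $V'$. This follows order by order from $t=\hat y\hat y'$. So $\mathcal J$ is a locally free right module reducing to $\cO(-V')$, and all sections of $\cO(-V')$ on $\fY_1$ lift to $\mathcal J$.

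Given $q\in C^+$, choose lifted sections $a_0,\dots,a_{2m+1}$ such that the reduction of $a_0$ is nonzero at $q$ and the ratios of the reductions are coordinates at $q$. Off $A_0^+$ we have $a_i=a_0\hat x_i$ with $\hat x_i\in\cA$. By Lemma~\ref{coords}, $\cA$ extends near $q$. Also $t=a_0b$, where $a_0$ and $b$ lift equations of the transforms of $V'$ and $V$. Applying this to each curve of the ruling, we obtain a quantization $\cA^+$ of $\fY^+$. The pullbacks of $\cA$ and $\cA^+$ to $N$ agree in codimension one, so the induction hypothesis applies.
\end{proof}

\section{The Algebraic Intertwiners}

In this section $X$ and $Y$ are smooth affine irreducible complex varieties of dimension $n$, and $m=n+1$. Differential operators act on half-forms. We write $*$ for transposition.

\subsection{Adding a variable}
Put $\widetilde X=X\times\A^1_s$, and let $\Omega_X\subset T^*\widetilde X$ be the open set where the covector $\sigma$ dual to $s$ is nonzero. Then $J_X=\Omega_X/\Gm=T^*X\times\A^1$. Put $R_X=D(\widetilde X)[\partial_s^{-1}]$ and $\hbar=\partial_s^{-1}$.

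Let $E(X)\subset R_X$ be generated by $\hbar$, $s$, the functions $f\in\cO(X)$, and the operators $\hat v=\hbar L_v$, where $L_v$ is the Lie derivative along a vector field. The defining relations say that $\cO(X)$ is a subalgebra, that $v\mapsto\hat v$ is $\C$-linear, and that
\begin{gather}
\widehat{fv}=\tfrac12(f\hat v+\hat vf),\label{r1}\\
[\hat v,f]=\hbar\,v(f),\qquad[\hat v,\hat w]=\hbar\widehat{[v,w]},\qquad[s,f]=0,\qquad[s,\hat v]=\hbar\hat v,\label{r2}\\
[\hbar,f]=[\hbar,\hat v]=0,\qquad[s,\hbar]=\hbar^2.\label{r3}
\end{gather}
We have $E(X)/\hbar E(X)=\cO(J_X)$, and the centralizer of $\hbar$ is $D_\hbar(X)$. We give $f$ degree $0$ and $\hbar,s,\hat v$ degree $1$. Transposition fixes $f,s,\hat v$ and negates $\hbar$.

Let $\varphi:T^*X\to T^*Y$ be a symplectomorphism with $\varphi^*\theta_Y=\theta_X+dS$, where $\theta$ is the Liouville form. Together with $s\mapsto s-S$, it defines an isomorphism $J_X\to J_Y$. It also defines a homogeneous symplectomorphism $\Omega_X\to\Omega_Y$ preserving $\sigma$. We denote both by $\varphi$.

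\begin{thm}\label{alg}
There is a canonical isomorphism $\alpha_\varphi:E(Y)\to E(X)$ which fixes $\hbar$, commutes with $*$, and reduces to $\varphi^*$ modulo $\hbar$. It satisfies $\alpha_{\psi\varphi}=\alpha_\varphi\alpha_\psi$ and is compatible with complex conjugation.
\end{thm}

In particular $\alpha_\varphi$ induces isomorphisms $D_\hbar(Y)\to D_\hbar(X)$ and $R_Y\to R_X$.

\subsection{A semistable model}
For an integer $e\geq1$, let $\fX$ be the open set $\sigma_1\neq0$ in $T^*(X\times\A^1_{s_1})\times\A^1_t$. Over $t\neq0$ we identify it with $\Omega_X\times\Gm$ by $s=t^{-e}s_1$ and $\sigma=t^e\sigma_1$. A function $a$ on $J_X$ has degree at most $d$ exactly when $t^{ed}a$ is regular on $\fX$.

\begin{lemma}\label{model}
For some $e$ there is a smooth variety $\cZ$ over a neighborhood of $0\in\A^1_t$ with the following properties. Over $t\neq0$ it is open in $\widetilde Y\times\Gm$. Its relative logarithmic cotangent bundle $\fY$ is a family. The birational map $g:\fX\dashrightarrow\fY$ induced by $\varphi$ is an open immersion at the generic point of $\fX_0$. It satisfies the hypotheses of Proposition~\ref{key} near a general point of every prime divisor $\Delta\subset\fX_0$.
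\end{lemma}

\begin{proof}
Let $Z$ be a smooth projective compactification of $\widetilde Y$. Start with $e=1$ and flatten the graph of $\fX\dashrightarrow Z\times\A^1$ by a blow-up of the target \cite[Th\'eor\`eme~5.2.2]{RG}. Then apply semistable reduction \cite{KKMS}, which replaces $t$ by some $t^e$. We get a smooth $\overline\cZ$, projective and birational over $Z\times\A^1$ near $t=0$, with reduced simple normal crossing special fibre. The normalized graph $W$ of $\fX\dashrightarrow\overline\cZ$ has fibres of dimension at most $m$ over $\overline\cZ$. Hence
\begin{equation}\label{codim}
\text{a subset of codimension $c$ in $\overline\cZ$ has preimage of codimension $\geq c$ in $W$.}
\end{equation}
In particular each component of $W_0$ dominates a component of $\overline\cZ_0$.

Let $B\subset\overline\cZ$ be the closure of the locus in $\{t\ne0\}$ where $\overline\cZ$ is not locally isomorphic to $\widetilde Y\times\Gm$ under the birational map. Let $\cZ$ be the complement of $B$ and of the triple points. We check that the fibre $W_\Delta$ over the generic point of $\Delta$ maps into $\cZ$.

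Its points have codimension at most $2$. By \eqref{codim} it avoids the triple points and the components of $B$ of codimension at least $2$. If it met the preimage of a divisorial component of $B$, it would meet a prime divisor of $W$ mapping into $B$. This divisor dominates the $t$-line by \eqref{codim}. It meets $W_\Delta$, so it is not exceptional over $\fX$. But $\fX\to\widetilde Y\times\Gm$ is smooth over $t\neq0$, so its generic point maps to a point of codimension at most one. Over such a point $\overline\cZ\to Z\times\A^1$ is an isomorphism, a contradiction.

The map $g$ is a rational section of the pullback of $\fY\to\cZ$ to $W$. We show that it is regular near $W_\Delta$. By normality it suffices to check the components $E$ of $W_0$. At the generic point of $E$, write the section as $\sum\kappa_i\,dy_i$ in relative coordinates $y_i$ on $\cZ$. This form is the relative Liouville form of $\fX$, so it is regular. The $y_i$ are algebraically independent on $E$. In characteristic zero, the $dy_i$ are therefore part of a basis of the relative differentials modulo torsion. Hence the $\kappa_i$ are regular.

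The same argument shows that $g$ is defined at the generic point of $\fX_0$. It is birational and \'etale there, so it is an open immersion. Hypothesis (b) follows from \eqref{codim}. For (a), complete $t,\sigma_1$ to local coordinates by regular functions on $\fX$, and multiply these by a large power of $\sigma_1$. Since $\varphi$ is an isomorphism, the resulting coordinates are regular on $T^*\widetilde Y\times\Gm$.
\end{proof}

\subsection{Construction of the lift}
Take the Rees algebra, with parameter $h$, of relative logarithmic differential operators on logarithmic half-forms on $\cZ$. Its $h$-adic microlocalization is an algebraic quantization of $\fY$. It carries the anti-involution $*$, with $h^*=-h$. Over $t\neq0$ it is the corresponding sheaf for $\widetilde Y$. By pullback we obtain a sheaf $\cA$ on the union $\fX^\circ$ of $\{t\neq0\}$ and the domain of $g$. The complement of $\fX^\circ$ has codimension at least $2$.

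\begin{lemma}\label{lift}
Each map $\Gamma(\fX^\circ,\cA/h^{k+1})\to\Gamma(\fX^\circ,\cA/h^k)$ is surjective.
\end{lemma}

\begin{proof}
The obstruction lies in $H^1(\fX^\circ,\cO)$. As $\fX$ is smooth and affine, this group embeds in $\bigoplus_\Delta H^2_\Delta(\cO_{\fX,\Delta})$. On a Zariski open set where $\Delta=\{u=v=0\}$ is smooth, write the obstruction as $c/(u^av^b)$. By Proposition~\ref{key} and Hartogs' theorem, it vanishes analytically near some point of $\Delta$ in this set. So $c\in(u^a,v^b)$ in the analytic local ring, and hence in the algebraic one.
\end{proof}

Let $\widehat E$ be the $\hbar$-adic completion of $E(Y)$. It is the algebra of sections of $\cA$ over $t\neq0$ that are independent of $t$ and invariant under simultaneous scaling of covectors and $h$. We identify $\widehat E/\hbar\widehat E$ with $\cO(J_X)$ through $\varphi$. Put
\[
F_d=\{b\in\widehat E:\ t^{ed}b\text{ extends to }\fX^\circ\}.
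\]
This is a multiplicative filtration stable under $*$. Every element of $E(Y)$ lies in some $F_d$.

The condition defining $F_d$ depends only on the local ring of the divisor of $\cZ$ dominated by $\fX_0$. Scaling $t$ preserves this ring, since it extends to an action on $\fX$. So does the derivation $t^{-e}\partial_s$, which extends to $\partial_{s_1}$. Thus $t^{-e}h\partial_s$ is a section of $\cA$ with invertible symbol $\sigma_1$, and $t^e\hbar$ is $h$ times a unit. It follows that $F_d\cap\hbar\widehat E=\hbar F_{d-1}$.

Symbols of elements of $F_d$ have degree at most $d$. Conversely, let $a$ have degree at most $d$. Lift $t^{ed}a$ by Lemma~\ref{lift}, taking homogeneous components for the two scalings at each order. This shows that $a$ is such a symbol. We obtain exact sequences
\begin{equation}\label{seq}
0\longrightarrow F_{d-1}\xrightarrow{\ \hbar\ }F_d\longrightarrow\cO(J_X)_{\leq d}\longrightarrow0 ,
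\end{equation}
and $F_d=0$ for $d<0$ by $\hbar$-adic separatedness. In particular $F_d\cap\hbar^{d+1}\widehat E=0$.

So $F_0=\cO(X)$, and the symbols of $\hat v$ and $s$ in $\cO(J_X)$ have unique $*$-invariant lifts to $F_1$. These lifts satisfy the relations of $E(X)$. Indeed, \eqref{r3} has degree at most $2$ and holds modulo $\hbar^3$. For the others, note that an element divisible by $\hbar^j$ with $*$-eigenvalue $(-1)^{j+1}$ is divisible by $\hbar^{j+1}$. Relation \eqref{r1} is invariant, has degree $1$, and holds modulo $\hbar$. The relations \eqref{r2} are anti-invariant, have degree at most $2$, and hold modulo $\hbar^2$. So all of them hold exactly.

By \eqref{seq} and induction on $d$, the resulting map $E(X)\to\bigcup F_d$ is an isomorphism. The inclusion $E(Y)\subset\bigcup F_d$ now defines an injective homomorphism
\[
\alpha:E(Y)\longrightarrow E(X).
\]
It fixes $\hbar$, commutes with $*$, and reduces to $\varphi^*$.

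\subsection{The composition law}
Fix a nonprincipal ultrafilter on the odd primes and an isomorphism of $\C$ with the ultraproduct of the fields $\overline{\mathbf F}_p$. Every object of finite presentation then has reductions for almost all $p$, denoted by a subscript $p$.

For a smooth variety $Z$ in characteristic $p$, the algebra of crystalline differential operators is Azumaya of degree $p^{\dim Z}$. There is a canonical $p$-linear ring isomorphism $\Fr$ from $\cO(T^*Z)$ onto its center, given in \'etale coordinates by $x_i\mapsto x_i^p$ and $\xi_i\mapsto\partial_i^p$ \cite{BMR}. The center of $E(X_p)$ is generated by $\hbar^p$ and $\Fr(\cO(J_{X_p}))$. The elements of the latter ring are $*$-invariant.

\begin{prop}\label{frob}
For almost all $p$ we have $\alpha_p\circ\Fr=\Fr\circ\varphi_p^*$ on $\cO(J_{Y_p})$.
\end{prop}

\begin{proof}
Consider a nonzero relative differential operator $a$ on a smooth family over the $t$-line with irreducible special fibre. Write $a=t^ja'$ with $a'|_{t=0}\neq0$. Put $\ord(a)=j$, and let $\lt(a)$ be $t^j$ times the principal symbol of $a'|_{t=0}$. Both extend to the skew field of fractions, in any characteristic.

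We apply this to $X\times\A^1_{s_1}\times\A^1_t$, and to a small affine chart $\cZ^\circ$ at the divisor dominated by $\fX_0$. Near the generic point of $\fX_0$ both rings of operators embed in $\cA[1/h]$, compatibly with $\alpha$. There $\lt$ is the leading coefficient, first in $t$ and then in $h$. So the extension of $\alpha$ to skew fields satisfies
\[
\lt(\alpha(a))=g^*\lt(a).
\]

The algebra $D(\cZ^\circ/\A^1)$ is finitely presented, so its map to the second skew field has reductions $\alpha_p$. The displayed identity reduces modulo $p$ for coordinate vector fields and for generators of $\cO(\cZ^\circ)$. By the PBW basis it then holds for all $a$. Hence $\alpha_p$ extends to an embedding of skew fields preserving $\ord$. Both have degree $p^m$, so $\alpha_p$ maps center to center.

On both sides $\ord(\Fr\,a)=p\,\ord_{\fX_0}(a)$, and on $E(X_p)$ we have $\ord=-e\deg$. So for $a\in\cO(J_{Y_p})$ the element
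\[
c=\alpha_p(\Fr\,a)-\Fr(\varphi_p^*a)\in E(X_p)
\]
has degree at most $p\deg\varphi_p^*a$. It is central, $*$-invariant, and divisible by $\hbar$. Therefore it is divisible by $\hbar^{2p}$. Thus $c=0$ whenever $\deg\varphi_p^*a\leq1$, and these $a$ generate $\cO(J_{Y_p})$.
\end{proof}

\begin{lemma}\label{rigid}
Let $\gamma$ be an endomorphism of $E(X)$ or $D_\hbar(X)$ which fixes $\hbar$, commutes with $*$, and is the identity modulo $\hbar$. If $\gamma_p$ fixes the image of $\Fr$ for almost all $p$, then $\gamma$ is the identity.
\end{lemma}

\begin{proof}
The map $\gamma_p$ is injective, so it extends to the skew field, whose center it fixes. Let $a$ be a rational function on $X_p$, or $s$, or $\hbar\partial_i$ in \'etale coordinates. Then $a^p$ is central, so $\gamma_p(a)^p=a^p$ and $\deg\gamma_p(a)=\deg a$. Hence $\gamma$ does not raise the degree of the generators $f,\hat v,s$. Each of them is the only $*$-invariant lift of its symbol in its degree.
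\end{proof}

\begin{proof}[Proof of Theorem~\ref{alg}]
By Proposition~\ref{frob} and Lemma~\ref{rigid}, any lifts of $\varphi$ and $\varphi^{-1}$ constructed above are inverse to each other. So $\alpha$ is an isomorphism, independent of the model. The same two statements give the composition law. The conjugate of a model for $\varphi$ is a model for $\overline\varphi$, which gives the last assertion.
\end{proof}

Lemma~\ref{rigid} also shows that the restriction of $\alpha_\varphi$ to $D_\hbar(Y)$ is the only $*$-equivariant $\C[\hbar]$-linear lift of $\varphi^*$ compatible with $\Fr$.

\section{The Fourier Transform}

Now let $X$, $Y$, $\varphi$ and $S$ be defined over $\R$, with $X$ and $Y$ geometrically irreducible. We assume that $X$ and $Y$ carry nowhere vanishing algebraic top forms, and use them to identify half-forms and half-densities with functions. A function is \emph{Schwartz} if its image under every algebraic differential operator is square integrable. For coefficients in a local system, we use flat frames on a finite semialgebraic open cover. Tempered distributions are denoted by $\cS'$.

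\begin{thm}\label{main}
For $\sigma\in\R^\times$ there are a unitary local system $\cL$ of rank one on $Y(\R)$, depending only on the sign of $\sigma$, and a unitary operator $\cF_\varphi:L^2(X(\R))\to L^2(Y(\R),\cL)$ with the following properties. It maps $\cS(X(\R))$ onto $\cS(Y(\R),\cL)$, and $b\,\cF_\varphi=\cF_\varphi\,\alpha_\varphi(b)$ for all $b\in D_\hbar(Y)$, where $\hbar=1/(i\sigma)$. The pair $(\cL,\cF_\varphi)$ is unique up to a phase on each connected component.
\end{thm}

Write $\alpha=\alpha_\varphi$. The Fourier transform in $s$ identifies $R_X$ with $D(X\times\Gm)$, by $\partial_s=i\sigma$ and $s=i\partial_\sigma$. The formal adjoint is the composite of $*$ and complex conjugation. By Theorem~\ref{alg}, $\alpha$ preserves formal adjoints.

\subsection{The equations of the kernel}
Let $\cN$ be $R_X$, regarded as a $D(\widetilde X\times\widetilde Y)$-module by
\[
(a\otimes b)\cdot u=a\,u\,\alpha(b^*).
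\]
We use primes for the coordinates $s',\sigma'$ on the second factor. Let $\Lambda\subset\Omega_X\times\Omega_Y$ be the graph of $-\varphi$. It is a smooth connected conic Lagrangian.

\begin{prop}\label{kernel}
The module $\cN$ is regular holonomic, including at infinity. Away from $\{\sigma=\sigma'=0\}$, its characteristic cycle is $\Lambda$ with multiplicity one.
\end{prop}

\begin{proof}
As a module over $D(X\times\Gm\times Y\times\Gm)$, the ring $R_X$ is cyclic of Gelfand--Kirillov dimension $2m$, so it is holonomic. Direct image and Fourier transform preserve holonomicity. Thus $\cN$ is holonomic, and it is generated by $u_0=\hbar^k$ for large $k$.

To prove regularity we bound the support of $\cN_p$ over the center. By Proposition~\ref{frob}, its part with $\sigma\neq0$ is $\Lambda_p$, where we identify the center with functions through $\Fr$. The central element $\Fr(\sigma+\sigma')$ kills $\cN_p$.

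Consider $\cN_0=D(X\times Y)[\partial_s]\,u_0$. By generic flatness of $\cN_0/\partial_s\cN_0$, the reduction $\cN_{0,p}$ has no $\partial_s$-torsion. So it embeds in $\cN_{0,p}[\partial_s^{-1}]=D(X_p)[\partial_s^{\pm1}]$. Let $\Lambda'$ be the closure of the image of $\Lambda$ in $T^*(X\times Y)\times\A^1_\sigma$. By Proposition~\ref{frob}, the functions vanishing on $\Lambda'_p$ kill $u_0$ in $\cN_{0,p}$. Being central, they kill $\cN_p$. So the support of $\cN_p$ lies in the reduction of
\[
\Lambda\ \cup\ \bigl(\Lambda_0\times\A^2_{s,s'}\times\{\sigma=\sigma'=0\}\bigr),\qquad\Lambda_0=\Lambda'\cap\{\sigma=0\}.
\]
This is a conic Lagrangian, since $\Lambda_0$ is a limit of Lagrangians and is stable under scaling.

The same bound holds for each simple subquotient of $\cN$. Such a subquotient is the minimal extension of a connection on a smooth locally closed subvariety $\Sigma$. After shrinking $\Sigma$, the part of a conic Lagrangian lying over $\Sigma$ is contained in its conormal bundle. So the connection has nilpotent $p$-curvature for almost all $p$. By Katz's theorem \cite[Theorem~13.0]{Katz}, applied on curves, it has regular singularities. Hence $\cN$ is regular.

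Finally, $\partial_s+\partial_{s'}$ acts locally nilpotently, so $\sigma+\sigma'=0$ on the characteristic variety. Where $\sigma\neq0$, the microlocalization of $\cN$ is generated by $1$. It satisfies the relations $\alpha(b)\cdot1=1\cdot\alpha(b)$ for $b\in R_Y$, the right side being the action of $b^*$ on the second factor. Their symbols generate the ideal of $\Lambda$, so the cycle is $\Lambda$ or $0$. If it were $0$, the regular module $\cN$ would be pulled back from $X\times Y$. This is impossible because $\partial_s$ is invertible on $\cN$.
\end{proof}

\subsection{Real solutions}\label{real}
Fix a component $X_0$ of $X(\R)$, and let $Y_0$ be the component of $Y(\R)$ with $\varphi(T^*X_0)=T^*Y_0$. Fix a half-line $I=\pm\R_{>0}$.

\begin{prop}\label{exist}
There are a local system $\cL$ of rank one on $Y_0$ and a nonzero continuous map
\[
T:\cS(Y_0\times I,\cL)\longrightarrow\cS'(X_0\times I)
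\]
such that $\alpha(b)T=Tb$ for all $b\in R_Y$.
\end{prop}

\begin{proof}
Let $K$ be the complex of holomorphic solutions of $\cN$. It is a shifted perverse sheaf. By Proposition~\ref{kernel} and \cite[Theorem~11.3.3]{KS}, its microsupport over $\Omega_X$ or over $\Omega_Y$ is $\Lambda$, and it is simple along $\Lambda$. Put $M=X_0\times\R\subset\widetilde X(\C)$ and
\[
G=Rq_{2*}R\mathcal Hom(q_1^{-1}\C_M,K),
\]
where $q_1,q_2$ are the projections to $\widetilde X(\C)$ and $\widetilde Y(\C)$.

\smallskip\noindent\textbf{(1) The microlocal type of $G$.}
We use the theory of contact transformations for sheaves \cite[Sections~7.1--7.3 and Theorem~7.5.11]{KS}. A constructible kernel whose microsupport over $\Omega_X$ and over $\Omega_Y$ is the graph of an isomorphism, and which is simple along it, gives an equivalence between the microlocalized categories. No properness of supports is needed, and the direct images with and without proper support agree microlocally. The equivalence moves microsupports by the isomorphism and preserves simple sheaves. The shift changes by a constant, which depends only on the dimension and the shift of the kernel, and by half of an inertia index.

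As $\varphi$ and $S$ are real, the conormal bundle of $M$ is carried to that of $Y_0\times\R$. So $\MS(G)\cap\Omega_Y$ is the part of the latter bundle in $\Omega_Y$, and $G$ is simple along it.

The inertia index is that of three real Lagrangian planes: the vertical plane, the preimage of the vertical plane under $\varphi$, and the tangent plane to the conormal bundle of $M$. The involution $(x,\xi)\mapsto(\bar x,-\bar\xi)$ of $T^*\widetilde X(\C)$ preserves all three and negates the real symplectic form. So the index is zero. The shift of $K$ is fixed by perversity \cite[Theorem~10.3.12]{KS}. Hence $G$ has the same shift as in the case $\varphi=\mathrm{id}$. In that case $K$ is microlocally the constant sheaf on the diagonal, placed in degree $m$. By \cite[Proposition~6.6.1]{KS} we conclude that, microlocally at each point of $\MS(G)\cap\Omega_Y$,
\begin{equation}\label{type}
G\simeq\C_{Y_0\times\R}[-2m].
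\end{equation}

\smallskip\noindent\textbf{(2) A global class.}
Put $r=\im s'$. All covectors in $\MS(G)$ vanish on $\partial/\partial\operatorname{Re}s'$. So $G$ is pulled back from a complex $G_1$ on $Y(\C)\times\R_r$ \cite[Proposition~5.4.5]{KS}. For the same reason $G_1$ is constant along each of the half-lines $r>0$ and $r<0$. The direct image of $R\Gamma_{\{r\leq0\}}G$ on $Y(\C)$ is therefore $(R\Gamma_{\{r\leq0\}}G_1)|_{r=0}$.

This is the microlocalization of $G_1$ along $\{r=0\}$, evaluated on one of the two conormal rays. It depends only on the microlocal type of $G_1$ along that ray. By \eqref{type} it equals $\cL[-2m]$ for a local system $\cL$ of rank one on $Y_0$. Let $\cL_-$ be the pullback of $\cL$ to $Y_0\times\{r\leq0\}$, extended by zero. By adjunction,
\begin{equation}\label{class}
H^{2m}\RHom(\C_M\boxtimes\cL_-,K)=H^0(Y_0,\C)=\C .
\end{equation}

\smallskip\noindent\textbf{(3) Tempered solutions.}
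Kashiwara's comparison theorem \cite{Kash} states that, for $\cN$ regular holonomic and $Q$ an $\R$-constructible complex, $\RHom(Q,K)$ is the complex of solutions of $\cN$ in tempered cohomology $\mathrm{THom}(Q,\cO)$. We apply it on a projective compactification to $Q=\C_M\boxtimes\cL_-$.

The real factors $M$ and $Y_0$ contribute a shift by $2m-1$. What remains is the complex $\bar\partial_{s'}$ on $\cL^\vee$-valued tempered distributions on $M\times Y_0\times\C$ supported in $\{r\leq0\}$. This operator is injective. Without the support condition it is surjective, by division after a Fourier transform. So its cokernel consists of the tempered distributions on $M\times Y_0\times\{r>0\}$ holomorphic in $s'$, modulo those that are polynomial in $s'$.

Thus \eqref{class} gives a nonzero $D$-linear map from $\cN$ to this quotient. Take boundary values, apply the Fourier transform in $s'$, and restrict to the open half-line whose closure carries the result. This is injective on the quotient and makes $\partial_{s'}$ invertible. Since $1$ generates $\cN$ once $\partial_{s'}$ is inverted, the image $k$ of $1$ is nonzero.

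We have $(\partial_s+\partial_{s'})k=0$. After a Fourier transform in $s$ as well, $k$ is therefore the kernel of a nonzero operator $T$ as in the statement, for one of the two half-lines. The relations of $\cN$ say that $\alpha(b)T=Tb$. Using $\{r\geq0\}$ in place of $\{r\leq0\}$ gives the other half-line.
\end{proof}

\subsection{Unitarity}
In the next lemma $Z$ is a union of components of the real locus of a smooth affine variety. Coefficients in local systems of rank one are allowed.

\begin{lemma}\label{smooth}
\textup{(i)} Let $w\in\cS'(Z)$. Suppose there is one continuous seminorm on $\cS(Z)$ for which $bw$ is bounded for every algebraic differential operator $b$. Then $w$ is Schwartz.

\textup{(ii)} A continuous map between Schwartz spaces of local systems on $Z$ that commutes with all algebraic differential operators is induced by a map of local systems.
\end{lemma}

\begin{proof}
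(i) Embed the variety as a closed subset of an affine space and put $\langle z\rangle=(1+|z|^2)^{1/2}$. By the {\L}ojasiewicz inequality, each $z\in Z$ has a coordinate ball of radius $\geq c\langle z\rangle^{-C}$ on which the coordinate vector fields are combinations of finitely many fixed algebraic ones. The derivatives of the coefficients are polynomially bounded. Sobolev's inequality on these balls shows that each $bw$ is continuous and $O(\langle z\rangle^{C'})$, where $C'$ depends only on the seminorm. Now replace $b$ by $\langle z\rangle^{2j}b$.

(ii) The kernel of the map is killed by the ideal of the diagonal, so the map is multiplication by a distribution. This distribution is flat because the map commutes with vector fields.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $T$ be as in Proposition~\ref{exist}. A separately continuous form on Fr\'echet spaces is continuous, so $|\langle Tv,u\rangle|\leq q(v)q'(u)$ for two fixed seminorms. For $a\in R_X$ we have $aTv=T\alpha^{-1}(a)v$, which is again bounded for $q'$. By Lemma~\ref{smooth}(i), $T$ takes values in $\cS(X_0\times I)$. It is continuous into this space by the closed graph theorem.

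Since $\alpha$ preserves formal adjoints, the same argument shows that the adjoint $T^\dagger$ maps $\cS(X_0\times I)$ continuously to $\cS(Y_0\times I,\overline\cL{}^\vee)$. The operator $T^\dagger T$ is nonzero, nonnegative, and commutes with $R_Y$. By Lemma~\ref{smooth}(ii) it is a flat Hermitian metric on $\cL$. For this metric $T$ is an isometry. Likewise $TT^\dagger$ is a nonzero constant, and being a projection it equals $1$. So $T$ is unitary and is an isomorphism of Schwartz spaces.

The operator $T$ commutes with multiplication by $\sigma$. For each point $\sigma_0\in I$, dividing by $\sigma-\sigma_0$ gives an isomorphism $T_{\sigma_0}:\cS(Y_0,\cL)\to\cS(X_0)$. It intertwines $D_\hbar(Y)$ and $D_\hbar(X)$ at $\hbar=1/(i\sigma_0)$. The norm $\|T_\sigma v\|$ is continuous in $\sigma$ and $T$ is unitary, so every $T_\sigma$ is unitary. Let $\cF_\varphi$ be the sum of the operators $T_\sigma^{-1}$ over the components $X_0$. Uniqueness follows from Lemma~\ref{smooth}(ii).
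\end{proof}

\section{Examples}

\subsection{The nonlinear Weil representation}
Let $\mathrm{Symp}(F^{2n})$ be the group of polynomial symplectomorphisms of $F^{2n}$.

\begin{cor}\label{weil}
For $F=\R$ or $\C$, the map $\varphi\mapsto\cF_\varphi$ is a projective unitary representation of $\mathrm{Symp}(F^{2n})$ on $L^2(F^n)$. It preserves the Schwartz space and extends the Weil representation. The shear $\xi\mapsto\xi+df$ acts by multiplication by $e^{i\sigma\operatorname{Re}f}$.
\end{cor}

\begin{proof}
Restriction of scalars embeds $\mathrm{Symp}(\C^{2n})$ in $\mathrm{Symp}(\R^{4n})$, so we may take $F=\R$. Every $\varphi$ is exact and every local system is trivial. Theorem~\ref{alg} and uniqueness in Theorem~\ref{main} show that $\cF_{\psi\varphi}$ and $\cF_\psi\cF_\varphi$ differ by a phase. For linear maps and shears the evident lifts to $D_\hbar$ are compatible with $\Fr$ \cite[Section~7]{BKK}. So they equal $\alpha_\varphi$, and $\cF_\varphi$ is the classical operator.
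\end{proof}

\subsection{Automorphisms of the Weyl algebra}
Let $A_n$ be the complex algebra generated by the position and momentum operators on $\cS(\R^n)$. A \emph{$*$-automorphism} of $A_n$ is one that commutes with formal adjoints.

\begin{cor}\label{spatial}
Every $*$-automorphism $\beta$ of $A_n$ is conjugation by a unitary operator preserving $\cS(\R^n)$. In particular, the images of the position and momentum operators under $\beta$ are essentially self-adjoint and satisfy the Weyl relations.
\end{cor}

\begin{proof}
Specialize $\hbar=-i$. By \cite[Sections~5.2 and~6.2]{BKK}, the reductions $\beta_p$ act on the center, through $\Fr$, by symplectomorphisms of bounded degree with inverses of bounded degree. These define some $\varphi\in\mathrm{Symp}(\C^{2n})$. An automorphism in characteristic $p$ is determined by its action on the center \cite[Section~6.4]{BKK}. So Proposition~\ref{frob} gives $\beta=\alpha_\varphi$, and shows that $\beta$ determines $\varphi$. Conjugating $\alpha_\varphi$ by the formal adjoint gives $\alpha_{\overline\varphi}$. Hence $\varphi$ is real, and Theorem~\ref{main} applies.
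\end{proof}

\subsection{A nontrivial local system}\label{circle}
Let $X=Y=\{u^2+v^2=1\}\times\A^1_x$. Write $\vartheta$ for the angle, $\rho$ for its momentum, and $H=(x^2+\xi^2)/2$. Let $\varphi$ fix $\vartheta$, move $(x,\xi)$ by the flow of $H$ for time $\vartheta$, and send $\rho$ to $\rho-H$. This is an exact algebraic symplectomorphism.

Its evident lift sends $\hat\rho$ to $\hat\rho-\hat H$, where $\hat H=(x^2+\hat\xi^2)/2$. With $\epsilon=(-1)^{(p-1)/2}$ we have
\[
\Fr(\rho)=\hat\rho^{\,p}-\epsilon\hbar^{p-1}\hat\rho,\qquad\Fr(H)=\hat H^p-\epsilon\hbar^{p-1}\hat H ,
\]
so this lift is compatible with $\Fr$ and equals $\alpha_\varphi$. Hence $\cF_\varphi=\exp(-i\sigma\vartheta\hat H)$. The spectrum of $\sigma\hat H$ lies in $\frac12+\mathbf Z$. So $\cL$ has monodromy $-1$ around the circle.

\subsection{Symplectomorphisms that are not exact}\label{nonexact}
Every closed algebraic $1$-form on $T^*Y$ is the sum of an exact form and the pullback of a closed form $\eta$ on $Y$. This follows by decomposing it under scaling of the fibres. So any real algebraic symplectomorphism $T^*X\to T^*Y$ is an exact one followed by fibrewise translation by a closed real form $\eta$. The translation lifts to $\hat v\mapsto\hat v+\eta(v)$. It is implemented by multiplication by the multivalued function $\exp(i\sigma\int\eta)$, which preserves Schwartz spaces and twists $\cL$ by a unitary local system. Thus a unitary Fourier transform exists for every real algebraic symplectomorphism $T^*X\to T^*Y$, with $\cL$ now depending on $\sigma$.

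\end{document}
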